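\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{qst}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}

\title[Closed geodesics of generic metrics]{Closed geodesics of generic metrics \\ on compact orbifolds and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $C^\infty$-generic Riemannian metric on a closed manifold, or on a compact orbifold with isolated singularities, has either zero topological entropy or infinitely many closed geodesics. On a manifold the second alternative is a horseshoe. We deduce that a generic metric has infinitely many closed geodesics on every closed manifold of dimension at least two whose fundamental group is not of intermediate growth, and that only finitely presented groups of finite exponent and intermediate growth can obstruct the generic existence of a closed geodesic on a compact orbifold.
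\end{abstract}

\maketitle

\section{Introduction}

Every closed Riemannian manifold has a closed geodesic \cite{LF51}, and two basic questions lead beyond this fact. The first asks whether there are infinitely many if the dimension is at least two. For spheres this was recently settled in \cite{OAI26a}. For generic metrics it is known if the fundamental group is finite \cite{Hi84,Ra89,Ra94}, if the first Betti number is positive \cite{CM24}, and in several other cases \cite{RT18,SZ23}. For general infinite fundamental groups even the generic statement is open; see the introduction of \cite{CM24}. The second question asks whether every compact Riemannian orbifold of positive dimension has at least one closed geodesic. Work of Guruprasad and Haefliger \cite{GH06}, Dragomir \cite{Dr11}, and Lange and Zwickler \cite{LZ19} reduces it to quotients of contractible even-dimensional manifolds by infinite groups of finite exponent that act with isolated fixed points.

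The two questions share a difficulty. An infinite group may have very few conjugacy classes, and then the free loop space can have too little topology for variational methods. Such groups cannot be dismissed easily; for instance, an infinite finitely presented torsion group has now been constructed \cite{OAI26b}. What a large fundamental group does force is positive topological entropy of the geodesic flow. We show that for generic metrics this suffices. Here \emph{generic} means residual in the $C^\infty$ topology, closed geodesics are nonconstant and counted by their images, and a \emph{horseshoe} is a hyperbolic basic set of the geodesic flow other than a single orbit.

\begin{thm}\label{thm:A}
Let $\Orb$ be a compact connected orbifold of dimension at least two with at most isolated singularities. A generic Riemannian metric on $\Orb$ has either zero topological entropy or infinitely many closed geodesics. If $\Orb$ is a manifold, then a generic metric has either zero topological entropy or a horseshoe.
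\end{thm}

On surfaces positive entropy always yields a horseshoe, by a theorem of Katok \cite{Ka80}. In higher dimensions a measure of positive entropy may have vanishing Lyapunov exponents, and smooth systems of positive entropy need not have any periodic orbit \cite{He81}. For geodesic flows, Rifford proved a closing lemma in the $C^1$ topology on metrics \cite{Ri12}, and Irie proved one in the $C^\infty$ topology on surfaces \cite{Ir15}. The closest results to ours are due to Contreras \cite{Co10}, who obtains horseshoes by $C^2$-small perturbations provided that there are generically infinitely many closed geodesics, and to Contreras and Mazzucchelli \cite{CM24}, who obtain them by $C^\infty$-small perturbations from a closed geodesic that is minimal for a nonzero cohomology class. Theorem \ref{thm:A} needs neither a cohomology class nor a closed geodesic to start from.

\begin{cor}\label{cor:exp}
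Suppose in addition that the orbifold fundamental group of $\Orb$ has exponential growth. Then a generic metric has infinitely many closed geodesics. If $\Orb$ is a manifold, then a $C^\infty$-open and dense set of metrics has a horseshoe, and hence exponentially many closed geodesics in terms of length.
\end{cor}

A finitely generated group has \emph{intermediate growth} if its growth is neither polynomial nor exponential. Whether such a group can be finitely presented is a long-standing problem, and we know of no example; cf. \cite{Gri26}. Up to this problem we answer both of the above questions for generic metrics.

\begin{cor}\label{cor:mfd}
On a closed connected manifold of dimension at least two whose fundamental group is not of intermediate growth, a generic metric has infinitely many closed geodesics.
\end{cor}

\begin{cor}\label{cor:orb}
Let $\Orb$ be a compact connected orbifold of positive dimension, with arbitrary singularities. Then a $C^\infty$-open and dense set of metrics on $\Orb$ has a closed geodesic, unless the orbifold fundamental group has a finitely presented subquotient of finite exponent and intermediate growth that acts properly and cocompactly on a contractible manifold.
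\end{cor}

We prove Theorem \ref{thm:A} by closing up an almost periodic orbit that is typical for a measure of positive entropy. Its defect in the hyperbolic directions is absorbed by shadowing, as in \cite{Ka80}. The central defect has to be removed by a perturbation, and the usual obstacle is that the orbit meets the support of this perturbation many times. We therefore perturb first, by sparse random bumps at all scales, and choose the orbit afterwards. Positive entropy provides many geodesic segments with almost the same ends, and one of them meets a pair of bumps with any prescribed effect; see Section \ref{sec:random}. Exchanging boundedly many segments makes the defect so small that it can be removed at a place which the orbit visits only once; see Section \ref{sec:closing}.

The idea of steering a central direction by symbolic choices is familiar from the blenders of Bonatti and D\'iaz \cite{BD96}, and Gan and Shi close orbits by smooth perturbations along a one-dimensional central bundle \cite{GS20}. Section \ref{sec:free} adapts the compression argument of Ornstein and Weiss \cite{OW93}, and Section \ref{sec:random} uses the exposure of random data in rounds, a standard device in probabilistic combinatorics.

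Our method says nothing about a given metric or about flows of zero entropy, so both questions remain open for arbitrary metrics. A negative answer to the following question would make Corollary \ref{cor:orb} unconditional; compare \cite[Question 1.4]{LZ19}.

\begin{qst}
Can a group of finite exponent and intermediate growth act properly and cocompactly on a contractible manifold?
\end{qst}

\section{Preliminaries}

\subsection{Geodesic flows}
Until Subsection \ref{sub:cor} we let $\Orb$ be as in Theorem \ref{thm:A}, of dimension $n$, with a smooth metric $g$, and we let $P\subset\Orb$ be a finite set that contains the singular points. The local groups act freely on unit spheres, so the unit tangent bundle $X$ of $g$ is a closed manifold. By radial projection we regard the geodesic flow of any metric as a flow on $X$.

Fix an integer $k\ge3$. For $u\in C^k(\Orb)$ the geodesic flow $\phi_u^t$ of $g_u=e^{2u}g$ is generated by the $C^{k-1}$ vector field
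\begin{equation}\label{eq:field}
V_u=e^{-u}\big(V_0+(\nabla^\perp u)^{\mathrm{vert}}\big),
\end{equation}
where $\nabla^\perp u$ is the component of the gradient normal to the given unit vector. We put $f_u=\phi_u^1$ and write $\gamma_v$ for the geodesic with initial vector $v$. After scaling $g$ we may assume that its sectional curvatures lie in $(-1,1)$. We only consider functions $u$ that are so small in $C^k$ that the same holds for $g_u$ and $|u|\le 1/10$. Distances in $\Orb$ refer to $g$.

We embed $X$ into some $\R^q$ and set $F_u^t=\phi_u^t\circ\pi$, where $\pi$ is the nearest point projection of a tubular neighborhood onto $X$. Our estimates involve a small scale $r$ and a large time $T$. The letter $C$ and the $O$-notation stand for constants that depend on neither.

\subsection{Entropy and Lyapunov frames}\label{sub:entropy}
For $C^l$ maps of a closed manifold $X$, Yomdin \cite{Yo87} proved that
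\begin{equation}\label{eq:yomdin}
\limsup_{f'\to f \text{ in } C^l}\htop(f')\le \htop(f)+\frac{\dim X}{l}\log^+\|Df\|_\infty;
\end{equation}
see also \cite[Section 1]{Bu15}. In particular, entropy is upper semicontinuous on the space of smooth metrics.

If $f=f_u$ has positive entropy, then it has an ergodic probability measure $\mu$ of entropy $h>0$. Let $B_t(v,\sigma)$ be the $\sigma$-ball of the metric $d_t(v,v')=\max_{0\le s\le t}d(\phi_u^sv,\phi_u^sv')$. By the Brin--Katok formula \cite{BK83}, for almost every $v$ the upper and the lower limit of $-\frac1t\log\mu(B_t(v,\sigma))$ as $t\to\infty$ increase to $h$ as $\sigma\to0$.

Given a splitting $\R^q=E^-\oplus E^0\oplus E^+$ into coordinate subspaces and numbers $\lambda,\eps>0$, a \emph{model} is a block diagonal matrix $D=(D^-,D^0,D^+)$ with
\[
\|D^-\|\le e^{-\lambda},\qquad \|(D^0)^{\pm1}\|\le e^{\eps},\qquad \|(D^+)^{-1}\|\le e^{-\lambda}.
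\]
The Oseledets--Pesin reduction theorem \cite[Section S.2]{KM95} provides a splitting and a rational $\lambda>0$ with the following property. For every $\eps>0$ there are measurable maps $A\colon X\to \mathrm{GL}_q(\R)$ and $\Theta\colon X\to[1,\infty)$ such that, almost everywhere,
\[
\|A\|\le1,\qquad \|A^{-1}\|\le\Theta,\qquad \Theta\circ f^{\pm1}\le e^{\eps}\Theta,
\]
and $A(fv)^{-1}DF^1_u(v)A(v)$ is a model. We call the matrices $A(v)$ \emph{Lyapunov frames}. The normal space of $X$, on which $DF_u^1$ vanishes, is counted with $E^-$. The flow direction shows that $E^0\ne0$.

\subsection{Local perturbations}
Let $r$ be a small negative power of $2$. We choose a maximal $r$-separated subset of $\{x\in\Orb\mid d(x,P)\ge\sqrt r\}$ and call its points \emph{sites} of scale $r$. Fix a smooth radial function $\chi\colon\R^n\to[0,1]$ that equals $1$ for $|y|\le3$ and is supported in $|y|<4$, and put $\omega=k+3$. For a site $z$ with normal coordinates $y$ and an affine function $a$ on $\R^n$, viewed as a vector in $\R^{n+1}$, we define the \emph{bump}
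\[
w_{z,a}(y)=r^{\omega}\chi(y/r)\,a(y/r),\qquad \|w_{z,a}\|_{C^k}\le Cr^3|a|.
\]
A site $z$ is \emph{simple} for a geodesic $\gamma\colon[0,T]\to\Orb$ at time $t$ if $d(\gamma(t),z)<2r$ and if $d(\gamma(t'),z)>5r$ whenever $|t'-t|\ge40r$. For an integer $i$ we refer to $[i,i+1]$ as a \emph{step}. A site is \emph{early} for this step if it is simple at some time in $(i+0.1,i+0.4)$, and \emph{late} if it is simple at some time in $(i+0.6,i+0.9)$.

\begin{lem}\label{lem:control}
Let $z$ be an early and $z'$ a late site for the $g_u$-geodesic $\gamma_v|_{[0,1]}$. The map
\[
\Psi(a,a',s,x)=\phi^{1+s}_{u+w_{z,a}+w_{z',a'}}(x),\qquad |a|,|a'|\le1,\quad |s|\le1/2,
\]
has $C^2$-norm at most $C$. Its derivative in $(a,a',s)$ at $(0,0,0,v)$ has the form $Ra+R'a'+sV_u$ with $\|R\|,\|R'\|\le Cr^\omega$. Every $\Delta\in T_{f_uv}X$ is the image under this derivative of a triple with $|a|,|a'|\le Cr^{-\omega}|\Delta|$ and $|s|\le C|\Delta|$. Consequently, every point of $X$ at distance $\beta\le r^{2\omega}/C$ from $f_uv$ equals $\Psi(a,a',s,v)$ for a triple of norm at most $Cr^{-\omega}\beta$.
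\end{lem}

\begin{proof}
The $C^2$ bound follows from \eqref{eq:field}, since $k\ge3$. With $w=w_{z,a}$, variation of constants gives
\[
Ra=\int_0^1D\phi_u^{1-t}\big(-wV_u+e^{-u}(\nabla^\perp w)^{\mathrm{vert}}\big)(\phi_u^tv)\,dt .
\]
The integrand is $O(r^{\omega-1}|a|)$ and vanishes outside an interval of length $80r$. This bounds $R$. Let $z$ be simple at time $t$, let $ry_0$ be the coordinates of $\gamma_v(t)$, and take $a(y)=\langle\xi,y-y_0\rangle$ with $\xi\perp\dot\gamma_v(t)$. During the passage we have $w=O(r^{\omega+1}|\xi|)$ and $\nabla^\perp w=r^{\omega-1}(\chi\xi+O(r|\xi|))$, and $\chi=1$ for a time of at least $r$. Hence
\[
Ra=\varkappa\, r^\omega\big(D\phi_u^{1-t}\xi^{\mathrm{vert}}+O(r|\xi|)\big),\qquad 1/C\le\varkappa\le C .
\]
The same holds for $R'$ at a time $t'$ with $0.2\le t'-t\le0.8$. By the curvature bound and Rauch's theorem, the two transported vertical spaces and $V_u$ span $T_{f_uv}X$ with uniformly bounded coefficients. This gives the estimate for $\Delta$. The last claim follows from the inverse function theorem.
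\end{proof}

\begin{lem}\label{lem:nondeg}
Let $\gamma$ be a closed geodesic of a $C^k$ metric, or a geodesic homoclinic to a hyperbolic closed geodesic. Suppose that a small ball $B\subset\Orb\setminus P$ meets $\gamma$ in a single embedded arc and, in the second case, misses the closed geodesic. Then an arbitrarily $C^k$-small conformal change supported in $B$ makes $\gamma$ nondegenerate, respectively transverse. The change can be taken smooth if the metric is.
\end{lem}

\begin{proof}
Let $\psi\ge0$ be supported in $B$ and vanish on $\gamma$, with positive definite normal Hessian along a subarc. Multiplying the metric by $e^{2s\psi}$ keeps $\gamma$ geodesic and changes the curvature term of the Jacobi equation by $-s\operatorname{Hess}\psi$. In the first case we compare the graph of the linearized Poincar\'e map with the diagonal. In the second case we compare the unstable space, transported through $B$, with the stable space. In both cases we have a path of Lagrangian subspaces, parametrized by $s$, with crossing form $\pm\int\operatorname{Hess}\psi(J,J)$ at $s=0$. This form is definite, as a nonzero Jacobi field $J$ has isolated zeros. Crossings with nondegenerate crossing form are isolated \cite{RS93}, so the subspaces are transverse for small $s\neq0$.
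\end{proof}

\section{Geodesics that are typical for a measure of positive entropy}\label{sec:free}

A change of the metric affects all geodesics that cross its support, whatever their direction. We therefore need geodesics that keep away from given curves, and from themselves, in $\Orb$ rather than in $X$. Let $\Gamma\subset\Orb$. We call a time $t$ \emph{free} for $\gamma_v|_{[0,T]}$, with respect to $\Gamma$ and $r$, if $\gamma_v(t)$ has distance at least $2\sqrt r$ from $P$, and distance at least $20r$ from $\Gamma$ and from all $\gamma_v(t')$ with $t'\in[0,T]$ and $|t'-t|\ge40r$.

\begin{lem}\label{lem:free}
Let $\mu$ be an ergodic measure of $f_u$ with entropy $h>0$. There is a rational $c\in(0,1/2)$ such that for all $\alpha,\varsigma\in(0,1)$ and all large integers $T$ there is a set $\Omega_T\subset X$ with $\mu(\Omega_T)>1-\varsigma$ and the following property. Let $e^{-T}\le r\le e^{-\alpha T}$, let $\Gamma$ be a union of at most $r^{-c}$ geodesic arcs of $g_u$ of unit length, and let $Y\subset\Omega_T$ have measure at least $e^{-hT/2}$. Then for some $v\in Y$ and some step of $\gamma_v|_{[0,T]}$ the times of this step that are not free have measure at most $1/10$.
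\end{lem}

At a free time $t$ there is a site within distance $r$ of $\gamma_v(t)$, and this site is simple at time $t$. So the step in the lemma has at least $1/(400r)$ early sites and as many late sites, all at distance at least $19r$ from $\Gamma$ and from the other steps.

\begin{proof}
We drop the index $u$ and give $X$ a Riemannian metric that is invariant under $v\mapsto-v$. Let $\Lambda\ge1$ bound the speed of the flow and be such that $\phi^t$ is $e^{\Lambda|t|}$-Lipschitz. Choose a positive rational $c\le\min\{h,1\}/(100\Lambda)$, and put $\eps'=h\alpha/(200\Lambda)$. The Brin--Katok formula gives $\sigma>0$ and a set $\Omega$ of measure greater than $1-\varsigma/3$ such that for all $v\in\Omega$ and $t\ge0$
\begin{equation}\label{eq:BK}
\mu(B_t(v,\sigma))\ge e^{-(h+\eps')t}/C,\qquad \mu(B_t(v,5\sigma))\le Ce^{-(h-\eps')t}.
\end{equation}
By the first inequality $\Omega$ is covered by $Ce^{(h+\eps')t}$ sets of $d_t$-diameter at most $4\sigma$.

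We first exclude close returns. Fix $t_0>0$ with $d(\phi^tv,v)\ge|t|/C$ for all $v$ and $|t|\le t_0$. Put $\eta_0=e^{-\alpha T/10}$ and $\tau_0=\alpha T/(20\Lambda)$. Call $v\in\Omega$ \emph{returning} if there are $T\le s\le s'\le2T$ such that either $d(\phi^{s'}v,-\phi^sv)<\eta_0$, or $d(\phi^{s'}v,\phi^sv)<\eta_0$ and $s'-s\ge t_0$. Up to an error of $CT\sqrt{\eta_0}$, the orbit on $[s',s'+\tau_0]$ then repeats a part of the orbit on $[0,s']$. It does so backwards in the first case and with period $s'-s$ in the second. Consider two returning points of the same type whose pairs $(s,s')$ lie in a common square of side $T^{-2}$. If they are $4\sigma$-close for $d_{s'}$, then they are less than $5\sigma$ apart for $d_{s'+\tau_0}$. By \eqref{eq:BK} the returning points therefore have measure at most $CT^6e^{5\eps'T-h\tau_0}$, which tends to zero. Let $\Omega_T$ consist of those $v\in\Omega$ for which $f^{-T}v$ lies in $\Omega$ and is not returning. With $\eta=r^{1/10}\le\eta_0$ we obtain for $v\in\Omega_T$
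\begin{equation}\label{eq:self}
d(\phi^sv,\pm\phi^{s'}v)\ge\eta/C\qquad\text{if } s,s'\in[0,T] \text{ and } |s-s'|\ge\eta .
\end{equation}

Next we prolong the arcs of $\Gamma$ by one unit at both ends and let $\hat\Gamma\subset X$ be the set of their tangent vectors, with both signs. There are $Cr^{-c}$ points of $\hat\Gamma$ from which all others are reached by flowing for a time of at most $\sigma/\Lambda$. Put $\tau=\lfloor\log(1/\eta)/(2\Lambda)\rfloor$ and $J=\lceil T/\tau\rceil$, and note that $J\le C$. If $f^{j\tau}v$ is $\eta$-close to $\hat\Gamma$, then the orbit of $v$ on $[j\tau,(j+1)\tau]$ stays $2\sigma$-close to the orbit of one of these points. The vectors $v$ for which this happens for all $0\le j<J$ are thus covered by
\[
(Cr^{-c})^J\le Ce^{22c\Lambda T}\le Ce^{hT/4}
\]
sets of $d_T$-diameter at most $4\sigma$. By \eqref{eq:BK} those in $\Omega$ have measure less than $e^{-hT/2}$. So there are $v\in Y$ and an integer $i\in[0,T)$ with $d(f^iv,\hat\Gamma)\ge\eta$. For $t\in[i,i+1]$ the vectors $\pm\phi^tv$ then have distance at least $e^{-\Lambda}\eta$ from the tangent vectors of $\Gamma$.

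Finally, consider two geodesic arcs of length at most $\eta$ whose tangent vectors are $\eta/C$ apart up to sign. We claim that the first spends a time of at most $Cr/\eta$ in the $20r$-neighborhood of the second. Cut both into boundedly many pieces whose directions vary by much less than $\eta/C$. If two pieces are $20r$-close, lift them to a common chart, in each of the boundedly many possible ways. There all their chords make angles of at least $\eta/C'$, for a larger constant $C'$. So two points of the first piece that are $20r$-close to the second have distance $O(r/\eta)$, and the claim follows.

We apply this to subarcs of $\gamma_v|_{[i,i+1]}$, paired with subarcs of $\Gamma$ and, using \eqref{eq:self}, with subarcs of $\gamma_v|_{[0,T]}$ that are at least $\eta$ away in time. This excludes a set of times of measure at most $C(r^{-c}+T)r\eta^{-3}$. Passing within distance $C\eta$ of $P$ excludes a further set of measure $O(\eta)$. At any other time $t$ the arc $\gamma_v|_{[t-3\eta,t+3\eta]}$ is embedded and almost straight, so that $d(\gamma_v(t),\gamma_v(t'))\ge|t-t'|/2$ on it. Hence $t$ is free. The excluded measure tends to zero as $T\to\infty$.
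\end{proof}

\section{A random conformal factor}\label{sec:random}

\subsection{Chains}
Fix $u$, a splitting of $\R^q$ and numbers $\lambda,\eps>0$. A \emph{chain} is a sequence $(x_i,t_i,A_i,D_i)$ of points $x_i\in\R^q$ close to $X$, times $t_i\in[1/2,3/2]$, invertible matrices $A_i$ with $\|A_i\|<2$, and models $D_i$. Its \emph{jumps} and \emph{errors} are
\[
e_i=A_{i+1}^{-1}\big(F_u^{t_i}(x_i)-x_{i+1}\big),\qquad E_i=A_{i+1}^{-1}DF_u^{t_i}(x_i)A_i-D_i .
\]
A chain without jumps describes a geodesic. A $\mu$-typical orbit with its Lyapunov frames is a chain without jumps or errors. To \emph{move} a chain by $(\xi_i)$ means to replace $x_i$ by $x_i+A_i\xi_i$. This changes $E_i$ by $O(\|A_{i+1}^{-1}\||\xi_i|)$ and turns $e_i$ into
\begin{equation}\label{eq:move}
e_i+D_i\xi_i-\xi_{i+1}+E_i\xi_i+O(\|A_{i+1}^{-1}\||\xi_i|^2).
\end{equation}
The \emph{ends} of a chain indexed by $0\le i\le T$ are the data $(x_0,A_0,x_T,A_T)\in\R^{2q+2q^2}$.

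\subsection{Steering the central direction}
Let $\nu$ be the law of a uniformly distributed point in the ball of radius $2^{-l}$ in $\R^{n+1}$, where $l\ge0$ is itself random with probability proportional to $(l+1)^{-2}$. For each scale $r\le r_0$ we introduce $r^{-2}$ \emph{layers}. In each layer each site of scale $r$ is \emph{active} with probability $p=r/\log^2(1/r)$, and an active site $z$ carries a bump $w_{z,a}$ with $a$ distributed according to $\nu$. All choices are independent. Let $u$ be the sum of the bumps of all layers at all scales. The bumps of one layer have bounded overlap, so their sum has $C^k$-norm at most $Cr^3$. Hence the series converges in $C^k$, and $\|u\|_{C^k}\le Cr_0$ is as small as we wish.

Suppose that $f_u$ has an ergodic measure $\mu$ of entropy $h>0$, and let $c$ and $\lambda$ be as above. Given positive rationals $\alpha\le1/2$, $K$ and $\eps$, we associate with a scale $r$ the numbers
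\begin{equation}\label{eq:scales}
T=\lfloor\alpha^{-1}\log(1/r)\rfloor,\qquad \theta=r^{c/(4n+8)},\qquad \ell=\theta^{-1/20},\qquad \delta=r^K .
\end{equation}
We assume that $\eps$ is so small that $e^{2\eps T}\le\ell$. Fix also $\varsigma$ and a constant $\Theta_0$. We tile $\R^{2q+2q^2}$ by cubes of side $\delta$. A \emph{cell} is the set of all $v\in\Omega_T$ with $\Theta(v)\le\Theta_0$ for which $(v,A(v),f_u^Tv,A(f_u^Tv))$ lies in a given cube. A cell is \emph{large} if its measure is at least $e^{-hT/4}$.

The key ingredient in the proof of Theorem \ref{thm:A} is that a large cell can cancel any small central displacement.

\begin{lem}\label{lem:steer}
Almost every $u$ has the following property for all choices as above and all sufficiently small $r$. For every large cell and every $\zeta\in E^0\cap\delta\Z^q$ with $0<|\zeta|\le r^{2\omega+1}$ there is a chain, indexed by $0\le i\le T$, such that
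\begin{enumerate}
\item its ends are $\delta$-close to the cube of the cell,
\item $x_i\in X$, $\|A_i^{-1}\|<\ell$, $|t_i-1|\le r^2$ and $\|E_i\|\le2r^2$ for all $i$,
\item all jumps vanish except for one, $e_i$, and $|e_i+D_i^0\cdots D_0^0\zeta|\le C\ell^2\theta|\zeta|$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part of the proof involves no invariant measure. Fix a splitting and rationals $c,\lambda,\alpha,K,\eps$. Then fix a scale $r$, a layer of this scale, a cube, and a vector $\zeta$. Let $u'$ be $u$ minus the bumps of this layer. We condition on $u'$, which is independent of the layer. A \emph{candidate} is a chain for $u'$ with $x_i=f_{u'}^ix_0\in X$, $t_i=1$, $\|A_i^{-1}\|<\ell$ and $\|E_i\|<r^2$ whose ends lie in the open $\delta$-neighborhood of the cube.

We expose the sites of the layer in rounds. A candidate is \emph{eligible} if its geodesic has distance greater than $5r$ from all sites found to be active so far, and if one of its steps has at least $1/(400r)$ unexposed early sites and as many unexposed late sites. These conditions are open in $(x_0,(A_i),(D_i))$. So if there is an eligible candidate, we may choose the first one in a fixed countable dense set, which makes the procedure measurable. If there is none, we stop.

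Let $[i,i+1]$ be the first such step of the chosen candidate, and put
\[
\Delta=-DF^1_{u'}(x_i)A_iD^0_{i-1}\cdots D^0_0\zeta\in T_{x_{i+1}}X .
\]
For each pair $z,z'$ of an unexposed early and an unexposed late site, Lemma \ref{lem:control} writes $\Delta=Ra_*+R'a_*'+sV_{u'}$ with $|a_*|,|a'_*|,|s|\le b:=Cr^{-\omega}\ell|\zeta|$. Now we expose all sites within distance $5r$ of the geodesic. There are at most $CT/r$ of them. The round is \emph{successful} if the only active ones among them form such a pair $z,z'$, with parameters within distance $\theta b$ of $a_*$ and $a'_*$. Since $\delta\le b\le 1/4$, a ball of radius $\theta b$ around $a_*$ or $a_*'$ has $\nu$-measure at least $\theta^{n+1}/(C\log^2(1/r))$. Given the earlier rounds, the probability of success is therefore at least
\[
\Big(\frac{p}{400r}\Big)^2\Big(\frac{\theta^{n+1}}{C\log^2(1/r)}\Big)^2(1-p)^{CT/r}\ge r^{c/2}.
\]
Hence the probability that $\lfloor r^{-c}/T\rfloor$ rounds take place and all of them fail is at most $\exp(-r^{-c/3})$. The number of layers, relevant cubes and vectors $\zeta$ is polynomial in $1/r$. By the Borel--Cantelli lemma, almost surely no such failure occurs once $r$ is small, for each of the countably many choices of the splitting and the rationals. By Chernoff's bound we may also assume that, for small $r$, no site of scale $r$ is active in more than $2pr^{-2}$ layers.

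Now fix such a function $u$, a measure $\mu$ and a large cell $Y$. A geodesic of length $T$ passes within distance $10r$ of at most $CT/r$ sites. Since $Tp/r\to0$, these sites are active in fewer than half of the layers altogether. By averaging we find a layer and a set $Y'\subset Y$ with $\mu(Y')\ge\mu(Y)/2$ whose geodesics $\gamma_v|_{[0,T]}$ keep distance $10r$ from the active sites of this layer. They are also geodesics of the corresponding metric $g_{u'}$, and together with their Lyapunov frames they are candidates for the cube of $Y$.

Consider the procedure for this layer, this cube and $\zeta$. As $\|u-u'\|_{C^2}\le Cr^3$, each step of a candidate is $r$-close to a unit geodesic arc of $g_u$. So before each of the first $\lfloor r^{-c}/T\rfloor$ rounds the exposed sites lie within distance $6r$ of at most $r^{-c}$ such arcs. By Lemma \ref{lem:free} some $v\in Y'$ gives an eligible candidate. Hence all these rounds take place, and one of them is successful.

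We take the candidate of this round, set $t_i=1+s$ in its distinguished step, and regard it as a chain for $u$. The other steps miss the bumps of the layer, so they have no jumps and keep their errors. The distinguished step only meets the bumps at $z$ and $z'$. By Lemma \ref{lem:control} its error changes by $O(\ell b)$, which is less than $r^2$, and
\[
F_u^{1+s}(x_i)-x_{i+1}=\Delta+O(r^\omega\theta b+b^2)=\Delta+O(\ell\theta|\zeta|).
\]
Here we used $|\zeta|\le r^{2\omega+1}$. Since the error of the candidate is less than $r^2$, the vector $A_{i+1}^{-1}\Delta$ differs from $-D_i^0\cdots D^0_0\zeta$ by at most $r^2\ell|\zeta|$. This proves (3).
\end{proof}

\section{Closed geodesics of generic metrics}\label{sec:closing}

\subsection{Closing up a typical orbit}
In this subsection we fix a function $u$ as in Lemma \ref{lem:steer} and assume that $f=f_u$ has positive entropy. We choose $\mu$, $h$, $c$ and $\lambda$ as before, and then the remaining constants in the following order. Take an integer $K_*$ with $cK_*\ge(2\omega+3)(q+q^2)+1$ and put
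\[
r_*=r^{K_*},\qquad \beta_j=r^{2\omega+2}\theta^{j/2}.
\]
Take an integer $m$ with $\beta_m\le r_*^{4\omega}$, and define $K$ by $\delta=\theta\beta_m$. Choose $\alpha$ so small that
\[
r_*\ge e^{-T},\qquad e^{-\lambda T}\le\theta,\qquad \delta^{-2q-2q^2}\le e^{hT/8}.
\]
Put $T_1=(3m+6)T$ and choose $\eps\le\lambda/4$ so small that $e^{3\eps T_1}\le\ell$. By \eqref{eq:scales} these choices can be made independently of $r$. Finally, put $\varsigma=1/(10m+20)$ and choose $\Theta_0$ with $\mu(\Theta\le\Theta_0)>1-\varsigma$. From now on $r$ is sufficiently small. In particular, $\ell$ exceeds any given constant times $T_1e^{2\eps T_1}$.

We call $[2jT,(2j+1)T]$ the $j$-th \emph{block}, for $0\le j\le m+1$. All blocks lie in the \emph{window} $W=[-(m+1)T,(2m+3)T]$.

\begin{lem}\label{lem:chain}
There is a periodic chain of period $L$, with $2T_1\le L\le r_*^{-c}/10$, that has the following properties.
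\begin{enumerate}
\item The jumps and errors vanish outside $[-(m+1)T,2mT)$ modulo $L$. Moreover, $|e_i|\le\beta_m$, and $\|E_i\|$, $|t_i-1|$ and $d(x_i,X)$ are $O(r^2)$.
\item We have $\|A_i^{-1}\|\le\ell$ on $W$, and $\|A_i^{-1}\|\le\Theta_0e^{\eps\operatorname{dist}(i,L\Z)}$ outside $W+L\Z$.
\item On each of the blocks $m$ and $m+1$ the chain is the orbit of a point of a large cell, with its Lyapunov frames.
\end{enumerate}
\end{lem}

\begin{proof}
There are at most $Ce^{hT/8}$ cells, so the large ones cover a set of measure at least $1-3\varsigma$. The vectors $v$ for which $f^{2jT}v$ lies in a large cell for all $0\le j\le m+1$ thus have measure at least $1/2$. Put $\rho=r^{2\omega+3}$. These vectors contain a set of measure at least $\rho^{q+q^2}/C$ on which $(v,A(v))$ varies by at most $\rho$. Poincar\'e recurrence for $f^{2T_1}$ gives $v$ and $L$ such that $v$ and $f^Lv$ lie in this set and $2T_1\le L\le CT_1\rho^{-q-q^2}\le r_*^{-c}/10$. The points $f^iv$, $0\le i<L$, with their Lyapunov frames define a periodic chain that satisfies (2). Its only jump and error occur at $i=-1$, and both are at most $C\ell^2\rho\le\beta_0$.

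We show by induction on $j\le m$ that this chain can be modified in the interior of $I_j=[-(j+1)T,2jT)$ so that the jumps and errors vanish outside $I_j$ and $|e_i|\le\beta_j$, while (2) and the $O(r^2)$ bounds hold. The case $j=0$ is done. Assume the claim for some $j<m$. The central jumps, transported to the start of the $j$-th block, add up to
\[
\zeta'=\sum_{i\in I_j}D^0_{2jT-1}\cdots D^0_{i+1}e_i^0,\qquad|\zeta'|\le\ell\beta_j .
\]
Choose a nonzero $\zeta\in E^0\cap\delta\Z^q$ within distance $C\delta$ of $\zeta'$. Then $|\zeta|\le2\ell\beta_j\le r^{2\omega+1}$. The $j$-th block is still unmodified. We replace it by the chain that Lemma \ref{lem:steer} provides for its cell and $\zeta$, keeping the old ends. This changes the first and last jump and error of the inserted chain by $O(\ell^2\delta)$. Now all jumps are $O(\ell^2\beta_j)$.

On $[-(j+2)T,(2j+2)T]$ we solve $\xi_{i+1}=D_i\xi_i+e_i$, with $\xi^-=\xi^0=0$ at the left endpoint and $\xi^+=0$ at the right endpoint. Then $|\xi_i|\le C\ell^3\beta_j$. There are no jumps in the first and last $T$ steps. So at the two endpoints and at their neighbors the components $\xi^\pm$ are at most $C\ell^3e^{-\lambda T}\beta_j\le C\ell^3\theta\beta_j$. The central component vanishes to the left of $I_j$ and equals $\zeta'$ at $2jT$. By Lemma \ref{lem:steer}(3) and $\delta\le\theta\beta_j$, it is at most $C\ell^4\theta\beta_j$ from $(2j+1)T$ on.

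We move the chain by $\xi_i$ at the interior indices and leave the two endpoints fixed. By \eqref{eq:move} the new jumps are at most
\[
C(\ell^4\theta+r^2\ell^3+\ell^7\beta_j)\beta_j\le\theta^{1/2}\beta_j=\beta_{j+1}.
\]
The points and errors change by $O(\ell^4\beta_j)$, which is less than $r^2$. Since $m$ does not depend on $r$, this completes the induction.
\end{proof}

An open chain whose jumps lie near its two ends can be turned into a geodesic.

\begin{lem}\label{lem:shadow}
Consider a chain indexed by $0\le i\le L'$ with $d(x_i,X)\le r$, and put $\varrho_i=\max\{0,\min\{i,L'-i\}-T_1\}$. Suppose that
\[
\|A_i^{-1}\|\le\ell e^{\eps\varrho_i},\qquad\|E_i\|\le r,\qquad|e_i|\le\beta e^{-\lambda\varrho_i/2}
\]
for some $\beta\le r$. Then a move with $|\xi_i|\le\ell^2\beta e^{-\lambda\varrho_i/2}$ removes all jumps.
\end{lem}

\begin{proof}
Give sequences the norm $\max_i|\xi_i|e^{\lambda\varrho_i/2}$. Let $S$ assign to a sequence $(e'_i)$ the solution of $\xi_{i+1}=D_i\xi_i+e'_i$ with $\xi_0^-=0$, $\xi_{L'}^+=0$ and $\xi^0_{\lfloor L'/2\rfloor}=0$. On the hyperbolic components $S$ has norm at most $C$, because $|\varrho_i-\varrho_j|\le|i-j|$. If $j$ lies between $i$ and $L'/2$, then $\varrho_j\ge\varrho_i+\max\{0,|i-j|-T_1\}$. As $\eps\le\lambda/4$, the norm on the central component is thus at most $CT_1e^{\eps T_1}$. Hence $\|S\|\le\ell$.

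Let $Q(\xi)$ be the quadratic remainder in \eqref{eq:move}. It has norm at most $C\ell\|\xi\|^2$. So the continuous map $\xi\mapsto S(e+E\xi+Q(\xi))$ sends the ball of radius $\ell^2\beta$ into the ball of radius $\ell(\beta+r\ell^2\beta+C\ell^5\beta^2)\le\ell^2\beta$. A fixed point, which exists by Brouwer's theorem, is the required move.
\end{proof}

\begin{prp}\label{prp:close}
Let $\Gamma_0$ be a finite union of closed geodesics of $g_u$, and let $\kappa>0$.
\begin{enumerate}
\item There is $u_1$ with $\|u_1-u\|_{C^k}<\kappa$, which differs from $u$ only in two small balls disjoint from $\Gamma_0\cup P$, such that $g_{u_1}$ has a nondegenerate closed geodesic $\gamma$ not contained in $\Gamma_0$.
\item Let $g_1$ be a smooth metric sufficiently $C^k$-close to $g_{u_1}$ for which the continuation of $\gamma$ is hyperbolic. Then there is a smooth $w$ with $\|w\|_{C^k}<\kappa$ such that $e^{2w}g_1$ has a hyperbolic closed geodesic with a transverse homoclinic.
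\end{enumerate}
\end{prp}

\begin{proof}
Take the chain of Lemma \ref{lem:chain}. Let $\Gamma$ be the union of $\Gamma_0$ and all arcs $\gamma_{\pi(x_i)}([0,2])$. It consists of at most $r_*^{-c}/2$ unit arcs. We apply Lemma \ref{lem:free} at the scale $r_*$ to the cell of block $m$. This gives a vector $v'$ in the cell and a step of $\gamma_{v'}|_{[0,T]}$ with an early site $z$ and a late site $z'$ of scale $r_*$, both at distance at least $19r_*$ from $\Gamma$ and from the other steps. We replace block $m$ by the orbit of $v'$ with its Lyapunov frames, again keeping the old ends. The new jumps and errors are at most $C\ell^2\delta\le\beta_m$.

Now we remove the distinguished step. What remains is an open chain, and every index of $W$ is within $T_1$ of one of its ends. So Lemma \ref{lem:shadow} applies with $\beta=\beta_m$. It yields an orbit segment of $\phi_u$ from a vector $y'$ to a vector $y$, where $y$ and $y'$ are $C\ell^2\beta_m$-close to the initial and the final vector of the removed step. The corresponding geodesic stays $r_*$-close to $\Gamma$ and the other steps, so it misses the $5r_*$-balls around $z$ and $z'$. Moreover, $z$ and $z'$ are early and late sites for $\gamma_y|_{[0,1]}$, and $d(f_uy,y')\le C\ell^2\beta_m$.

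By Lemma \ref{lem:control} there are bumps at $z$ and $z'$ after whose addition the orbit of $y$ reaches $y'$. Their $C^k$-norm is at most $Cr_*^{3-\omega}\ell^2\beta_m\le r_*^{3\omega}/2$. The resulting closed geodesic $\gamma$ crosses the $3r_*$-ball around $z$ in a single arc. Lemma \ref{lem:nondeg} makes it nondegenerate, and we obtain $u_1$ with $\|u_1-u\|_{C^k}\le r_*^{3\omega}$. This proves (1).

For (2) we use chains for the flow of $g_1$. Lemma \ref{lem:shadow} only relies on $C^2$ bounds, and for fixed $r_*$ the conclusions of Lemma \ref{lem:control} persist under $C^3$-small changes of the metric. So both lemmas apply if $g_1$ is close enough to $g_{u_1}$. The continuation of $\gamma$ is then described by a periodic chain without jumps and with errors at most $r$. Its frames and models are those used above, and its points are $r_*^{3\omega}$-close to the previous ones.

Apply Lemma \ref{lem:free} at the scale $r_*$ to the cell of block $m+1$ and the set $\Gamma\cup\gamma_{v'}([0,T])$. We obtain a vector $v''$ and a distinguished step of its geodesic. In one period of the chain, now indexed by $\Z$, replace block $m+1$ by the $f_u$-orbit of $v''$, keeping the old ends. The errors are still at most $r$, and the jumps, all in this block, are $O(\ell^2 r_*^{3\omega})$. Removing the distinguished step leaves two half-infinite chains. Truncate either of them at a copy of the window and apply Lemma \ref{lem:shadow}. As the truncation tends to infinity, a subsequence of the moves converges to a move that decays exponentially.

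We thus obtain a forward orbit and a backward orbit that are asymptotic to the closed geodesic. They end $O(\ell^4r_*^{3\omega})$-close to the two ends of the removed step. As before, they and the closed geodesic miss the balls around the two new sites, so Lemma \ref{lem:control} joins them by two smooth bumps. The result is a homoclinic geodesic, and Lemma \ref{lem:nondeg} makes it transverse.
\end{proof}

We can now prove Theorem \ref{thm:A}. For manifolds we also use a theorem of Contreras \cite[Theorem C]{Co10}: there is a residual set of smooth metrics for which the existence of a nonhyperbolic closed geodesic implies the existence of a horseshoe.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\mathcal U$ be either the set of smooth metrics with at least a given number of nondegenerate closed geodesics or, for a manifold, the set of smooth metrics with a horseshoe. For $h_0>0$ the set $\mathcal U\cup\{\htop<h_0\}$ is open by \eqref{eq:yomdin}. By Baire's theorem it suffices to show that it is dense. Suppose that it misses a nonempty open set $\mathcal V$, and pick $g\in\mathcal V$. In the first case we choose $g$ with the largest number of nondegenerate closed geodesics in $\mathcal V$.

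For all large $k$ the set $\mathcal V$ contains every smooth metric that is sufficiently $C^k$-close to $g$. A function $u$ of small $C^k$-norm is a $C^k$-limit of smooth functions $u_j$ with $g_{u_j}\in\mathcal V$. Hence \eqref{eq:yomdin} gives
\[
\htop(f_u)\ge h_0-\frac{2n-1}{k-1}\log^+\|Df_u\|_\infty .
\]
The norm $\|Df_u\|_\infty$ is bounded in terms of $\|u\|_{C^2}$. So we can fix $k$ such that $f_u$ has positive entropy for every $u$ of small $C^k$-norm. We choose such a function $u$ as in Lemma \ref{lem:steer}.

In the first case we take $u$ so small that the nondegenerate closed geodesics of $g$ persist, and we let $\Gamma_0$ be the union of their continuations. By Proposition \ref{prp:close}(1) the metric $g_{u_1}$ has more nondegenerate closed geodesics than $g$. The same holds for a smooth approximation of $g_{u_1}$ in $\mathcal V$, contrary to the choice of $g$.

In the second case we approximate $g_{u_1}$ by a smooth metric $g_1\in\mathcal V$ in the residual set of Contreras. As $g_1$ has no horseshoe, the continuation of $\gamma$ is hyperbolic. Proposition \ref{prp:close}(2) then yields a metric in $\mathcal V$ with a transverse homoclinic. It has a horseshoe by the Birkhoff--Smale theorem, which is again a contradiction.
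\end{proof}

\subsection{Proofs of the corollaries}\label{sub:cor}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Every $C^3$ metric on $\Orb$ has positive entropy. For manifolds this is due to Dinaburg \cite{Di71}, and the argument in \cite{Ma79} carries over. Indeed, the deck group acts freely on the unit tangent bundle of the universal orbifold cover. Join a regular base point by minimizing geodesics to the points of its orbit within distance $t$. For small fixed $\sigma$, at least a fraction $1/(Ct)$ of these geodesics project to orbits that are $\sigma$-separated for $d_t$. The claims now follow from Theorem \ref{thm:A}, since having a horseshoe is an open condition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mfd}]
For exponential growth we apply Corollary \ref{cor:exp}. For finite groups the claim is known \cite{Hi84,Ra89,Ra94}; see also \cite[Section 1]{RT18}. An infinite group of polynomial growth is virtually nilpotent \cite{Gr81}. In this case some finite cover has fundamental group $\Z$ or first Betti number at least two. Then every metric has infinitely many closed geodesics, by \cite{BH84} or by minimizing length in primitive homology classes, respectively.
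\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orb}]
We may assume that some metric on $\Orb$ has no closed geodesic. Then $\Orb=M/G$ is developable by \cite{GH06}, with $G$ its orbifold fundamental group. Among the components of fixed point sets of subgroups of $G$, including the trivial subgroup, choose one, $N$, of least positive dimension. It is totally geodesic for every invariant metric. Let $H$ be its pointwise stabilizer and $G_N$ its setwise stabilizer. By \cite[Corollary 3.2]{LZ19} the group $G'=G_N/H$ acts properly and cocompactly on $N$. By minimality the points of $N$ whose isotropy group is larger than $H$ form a discrete set $\tilde P$. So $\mathcal S=N/G'$ is a compact orbifold with isolated singularities, all contained in the finite image $P$ of $\tilde P$.

Closed geodesics of $\mathcal S$ map to closed geodesics of $\Orb$, so $\mathcal S$ has none for the metric above. Hence $\dim\mathcal S\ge2$, and $N$ is contractible by \cite[Theorem 1.2]{LZ19}. Thus $G'$ is the orbifold fundamental group of $\mathcal S$. It is finitely presented and infinite, and it has finite exponent by \cite[Property 5.4]{Dr11}. By \cite{Gr81} its growth is not polynomial. If its growth is intermediate, we are in the exceptional case. So suppose that it is exponential.

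The metrics on $\Orb$ that induce a metric with a nondegenerate closed geodesic on $\mathcal S$ form an open set. To see that this set is dense, fix a smooth metric on $\Orb$ and $k\ge3$. As in the proof of Corollary \ref{cor:exp}, all $C^k$ metrics on $\mathcal S$ have positive entropy. So Lemma \ref{lem:steer} and Proposition \ref{prp:close}(1), applied to $\mathcal S$ and $P$, give a suitable conformal factor $u_1$ on $\mathcal S$. It remains to extend $u_1$ to a $C^k$-small function on $\Orb$.

In normal coordinates at a point of $\tilde P$ the translates of $N$ are finitely many linear subspaces, which meet only at the origin by minimality. A lift $z\in N$ of a site of scale $r$ therefore has distance at least $\sqrt r/C$ from the other translates of $N$, and from its own images under $G\setminus H$. We extend $w_{z,a}$ to the $4r$-ball in $M$ by the same formula, with $a$ composed with the orthogonal projection onto $T_zN$. This extension is $H$-invariant. It descends to a function on $\Orb$ that restricts to $w_{z,a}$ on $\mathcal S$ and satisfies the same bound. The perturbation from Lemma \ref{lem:nondeg} extends in the same way. Hence $u_1$ extends to a $C^k$-small function on $\Orb$, and a smooth approximation of this function gives the required metric.
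\end{proof}

\end{document}
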